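\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mR}{\mathcal{R}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Jac}{Jac}

\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{mainrem}[mainthm]{Remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Towers of $p$-rank zero]{Optimal towers of $p$-rank zero\\ and lower bounds for Ihara's constant}
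\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every finite field we construct explicit asymptotically good towers of curves of $p$-rank zero. Over fields of square order they attain the Drinfeld--Vl\u{a}du\c{t} bound. The same construction improves the lower bound of Bassa--Beelen--Garcia--Stichtenoth for Ihara's constant $A(p^{2m+1})$, for every odd prime $p$ and every $m\ge 1$. It also improves the class field tower bounds for $A(p)$ at all primes $p\le 13$. For instance, $A(2)\ge 1/3$ and $A(3)\ge 6/11$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q$ be a power of a prime $p$. Ihara's constant $A(q)$ is the upper limit of $N/g$ over curves of genus $g\to\infty$ with $N$ rational points over $\F_q$. Drinfeld and Vl\u{a}du\c{t} \cite{DV} proved that $A(q)\le\sqrt q-1$, and equality holds when $q$ is a square \cite{Ihara,TVZ}. This paper has two goals. The first is to show that curves with this many points can have Jacobians with no $p$-torsion points at all. The second is to improve the lower bounds for $A(q)$ when $q$ is not a square.

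\subsection{Main results}

For a function field $L$ with constant field $\F_q$, write $N(L)$, $g(L)$ and $\gamma(L)$ for its number of rational places, its genus and its $p$-rank. The \emph{limit} of a tower $(L_n)$ is $\liminf N(L_n)/g(L_n)$. The tower is \emph{good} if its limit is positive, and \emph{optimal} if its limit is $A(q)$.

Cascudo, Cramer and Xing \cite{CCX} raised the problem of finding good towers with little torsion in their Jacobians, for use in secret sharing and in bilinear complexity. For $p$-torsion this leads to the problem of minimizing $\gamma/g$. In an optimal Garcia--Stichtenoth tower this ratio tends to $1/(\sqrt q+1)$, see \cite{BB,CCX}. Anbar, Stichtenoth and Tutdere \cite{AST} made it smaller than any given $\epsilon>0$ over fields of square order, at the expense of the limit. These works leave open whether $\gamma/g$ can tend to $0$ in a good tower. Our first result answers this question.

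\begin{mainthm}\label{main:optimal}
Let $q=rs$, where $r,s>1$ are powers of $p$. Choose elements $y_n$ in a separable closure of $\F_q(x)$ with
\[
y_0=1,\qquad y_n^q-y_n=x\,y_{n-1}^{r}\quad(n\ge1).
\]
Then the fields $L_n=\F_q(x,y_1,\dots,y_n)$ form a tower over $\F_q$, we have $\gamma(L_n)=0$ for all $n$, and the limit is at least
\begin{equation}\label{eq:BBGS}
2\Big(\frac1{r-1}+\frac1{s-1}\Big)^{-1}.
\end{equation}
In particular, for $r=s=\sqrt q$ this is an optimal tower of $p$-rank zero.
\end{mainthm}

For $q=p^{2m+1}$ with $m\ge1$, take $r=p^{m+1}$ and $s=p^m$. Then \eqref{eq:BBGS} is the lower bound for $A(q)$ due to Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS}, and to Zink \cite{Zink} when $m=1$. It is the best earlier bound known to us. We improve it in every odd characteristic.

\begin{mainthm}\label{main:odd}
Let $p$ be odd and let $q=p^{2m+1}$ with $m\ge1$. Then
\[
A(q)\ \ge\
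\begin{cases}
\dfrac{2(q-1)}{p^{m+1}+3+p^{-m}+q^{-1}}&\text{if }p\ge5,\\[2.5ex]
\dfrac{q-1}{2\cdot3^m+1}&\text{if }p=3.
\end{cases}
\]
In all cases this is strictly larger than \eqref{eq:BBGS} with $r=p^{m+1}$ and $s=p^m$.
\end{mainthm}

For $p\ge5$ the new bound exceeds $2p^m-2$, while \eqref{eq:BBGS} is less than $2p^m\cdot p/(p+1)$. For example, the bound for $A(27)$ rises from $3.2$ to more than $3.71$, and the bound for $A(125)$ rises from $48/7<6.86$ to more than $8.79$.

Over prime fields, the best earlier bounds come from class field towers, following Serre \cite{Serre}. Our construction also applies to these fields.

\begin{mainthm}\label{main:prime}
We have $A(2)\ge 1/3$. For every odd prime $p$,
\[
A(p)\ \ge\ \frac{2p(p-1)}{p^2+4p+1}.
\]
\end{mainthm}

The table compares this with the best earlier bounds known to us.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|lc|l}
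p&\text{earlier bound}&&\text{Theorem \ref{main:prime}}\\ \hline
2&0.3169\ldots&\text{\cite{DM}}&1/3=0.3333\ldots\\
3&0.4928\ldots&\text{\cite{DM}}&6/11=0.5454\ldots\\
5&8/11=0.7272\ldots&\text{\cite{AM,Temkine}}&20/23=0.8695\ldots\\
7&12/13=0.9230\ldots&\text{\cite{HS}}&14/13=1.0769\ldots\\
11&8/7=1.1428\ldots&\text{\cite{HS}}&110/83=1.3253\ldots\\
13&4/3=1.3333\ldots&\text{\cite{LM}}&52/37=1.4054\ldots
\end{array}
\]

The bounds in Theorems \ref{main:odd} and \ref{main:prime} are again obtained from explicit towers of $p$-rank zero. Over $\F_2$, one such tower is given by
\begin{equation}\label{eq:binary}
w_0=1,\qquad w_n^2+w_n=
\begin{cases}x\,w_{n-1}&\text{for $n$ odd},\\ x\,w_{n-1}^2&\text{for $n$ even}.\end{cases}
\end{equation}

The torsion limit $J_t(q,a)$ of \cite{CCX} is the infimum of
\[
\liminf_n\frac{\log_q\#\Jac(L_n)(\F_q)[t]}{g(L_n)}
\]
over families $(L_n)$ with limit at least $a$.

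\begin{maincor}\label{main:cor}
\begin{enumerate}
\item Every finite field admits a good tower of $p$-rank zero.
\item If $q$ is a square, then $J_{p^k}(q,\sqrt q-1)=0$ for all $k\ge1$.
\item Algebraic geometry codes over $\F_{125}$ exceed the Gilbert--Varshamov bound on an interval of relative distances.
\end{enumerate}
\end{maincor}

The value $125$ is the only non-prime $q\ge49$ for which the bounds of \cite{TVZ,BBGS} do not give the conclusion of (3).

\begin{mainrem}
We do not determine $A(q)$ for any non-square $q$. For $q=2^{2m+1}\ge8$ we only match \eqref{eq:BBGS}, and the new information is the vanishing of the $p$-rank. The bound of Theorem \ref{main:prime} is always less than $2$. For large $p$ it is therefore weaker than Serre's bound, which has order $\log p$.
\end{mainrem}

\subsection{The construction}

Our towers are generated over $\F_q(x)$ by the coefficients of an invertible matrix of power series $X=\sum X_nT^n$ satisfying a Lang equation
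\[
X^{(Q)}=e(x)\,X.
\]
Here $(Q)$ raises the coefficients to the $Q$-th power and fixes $T$. The matrix $e$ is polynomial in $x$ and $T$, and it is constant modulo $xT$ (Definition \ref{def:datum}). Constancy modulo $T$ makes the Galois group a pro-$p$ group. Constancy modulo $x$ makes the place $x=0$ split completely. Only $x=\infty$ ramifies, so the $p$-rank is zero throughout.

It remains to bound the genus, which we do without computing any ramification groups. Let $\deg$ be the pole order above $\infty$, normalized by $\deg x=1$. We say that $X$ has \emph{slope at most $c$} if, for every $i$, the coefficient of $\eta^i$ in
\[
X^{-1}\,e(x)^{-1}e(x+\eta)\,X
\]
has degree at most $ci$, uniformly in the power of $T$.

\begin{mainthm}\label{main:genus}
Suppose that $X$ has slope at most $c$, where $c>0$. Let $L$ be an extension of $\F_q(x)$ of finite degree $D$ inside the field generated by the coefficients of $X$. Then
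\[
\gamma(L)=0,\qquad N(L)\ge D+1,\qquad 2g(L)\le cD+1.
\]
\end{mainthm}

Thus an infinite tower of slope at most $c$ has limit at least $2/c$. We obtain small slopes by building $e$ from unipotent one-parameter subgroups.

\begin{mainrem}
Several ingredients have well-known antecedents. Equations of the above shape go back to Lang \cite{Lang}. They describe the torsion of Drinfeld modules and of Anderson's $t$-motives \cite{Anderson}, and Drinfeld modules underlie the towers of \cite{GS} and \cite{BBGS} (see also \cite{Elkies}). Galois covers of the line with a $p$-group and a single branch point are those studied by Harbater \cite{Harbater} and by Katz and Gabber \cite{Katz}. Tate modules of Drinfeld modules can have infinite wild inertia and yet bounded ramification breaks, see Mornev \cite{Mornev}. Abrashkin \cite{Abrashkin} has studied the ramification of nilpotent Lang equations. Finally, the proof of Theorem \ref{main:genus} is an elementary instance of the principle of Fontaine \cite{Fontaine} and Abbes--Saito \cite{AS} that a cover which splits over a disc has bounded ramification.
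\end{mainrem}

\subsection{Outline of the paper}

Section \ref{sec:prelim} lists the classical results that we use. In Section \ref{sec:towers} we define the towers and determine their splitting and their $p$-rank. Section \ref{sec:genus} contains the genus estimate. We prove Theorem \ref{main:optimal} in Section \ref{sec:cyclic}. In Section \ref{sec:two} we treat products of two one-parameter subgroups and deduce the remaining results.

\subsection{Conventions}

A \emph{tower} over $\F_q$ is an increasing sequence of function fields with constant field $\F_q$, with finite separable steps and with genus tending to infinity. Its limit is at most $A(q)$. We put $K=\F_q(x)$ and fix a separable closure $\Omega$ of $K$.

Let $R$ be an $\F_p$-algebra and $Q$ a power of $p$. For $y=\sum y_nT^n\in R[[T]]$ we write $y^{(Q)}=\sum y_n^QT^n$. We apply this operation to matrices entry by entry, so it is a ring homomorphism on matrices. The elementary matrices are denoted by $E_{ij}$. We often use the identity
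\[
VE_{ij}X=\col_i(V)\cdot\row_j(X).
\]

\section{Curves over finite fields}\label{sec:prelim}

This section collects standard facts. A general reference is \cite{Stichtenoth}.

\subsection{Rational places}

A function field $L$ with constant field $\F_q$ satisfies Weil's bound
\[
N(L)\le q+1+2g(L)\sqrt q.
\]
We also use the inequality $A(q)\le\sqrt q-1$ of \cite{DV}.

\subsection{The $p$-rank}

The $p$-rank is defined by $\#\Jac(L)(\overline{\F}_q)[p]=p^{\gamma(L)}$. It does not increase on passing to a subfield of finite index.

\begin{theorem}[Deuring--Shafarevich, see \cite{Crew}]\label{thm:DS}
Let $C'\to C$ be a Galois cover of smooth connected projective curves over $\overline{\F}_p$ whose group $G$ is a $p$-group. Let $e_P$ be the ramification index at $P\in C'$. Then
\[
\gamma(C')-1=|G|\,(\gamma(C)-1)+\sum_{P\in C'}(e_P-1).
\]
\end{theorem}

\subsection{Lang's theorem}

For every power $Q>1$ of $p$, the map $Z\mapsto Z^{(Q)}Z^{-1}$ from $\GL_d(\overline{\F}_p)$ to itself is surjective \cite{Lang}.

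\section{Lang towers}\label{sec:towers}

In this section we define our towers and prove all of Theorem \ref{main:genus} except the bound on the genus.

\subsection{Fundamental matrices}

\begin{definition}\label{def:datum}
A \emph{Lang datum} over $\F_q$ consists of a power $Q$ of $p$ with $q=Q^f$, and a matrix $e=e(x)\in\Mat_d(\F_p[x,T])$ such that
\[
e\equiv e_0 \pmod{xT}\qquad\text{for some }e_0\in\GL_d(\F_p)\text{ with }e_0^f=1.
\]
A \emph{fundamental matrix} is a matrix $X=\sum_{n\ge0}X_nT^n\in\GL_d(\Omega[[T]])$ with $X^{(Q)}=eX$.
\end{definition}

\begin{lemma}\label{lem:fundamental}
Every Lang datum has a fundamental matrix. If $X$ is one, then $X_0\in\GL_d(\F_q)$, and the solutions $v\in\Omega[[T]]^d$ of $v^{(Q)}=ev$ are the elements of $X\cdot\F_Q[[T]]^d$.
\end{lemma}

\begin{proof}
By Lang's theorem, the equation $X_0^{(Q)}=e_0X_0$ has an invertible solution. Any solution satisfies $X_0^{(q)}=e_0^fX_0=X_0$, so it has entries in $\F_q$. Write
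\[
X_0^{-1}e_0^{-1}eX_0=1+x\sum_{i\ge1}h_iT^i,\qquad h_i\in\Mat_d(\F_q[x]).
\]
Substitute $X_n=X_0W_n$, so that $W_0=1$. The equation $X^{(Q)}=eX$ becomes
\begin{equation}\label{eq:AS}
W_n^{(Q)}-W_n=x\sum_{i=1}^nh_iW_{n-i}\qquad(n\ge1).
\end{equation}
These are separable equations for the entries of $W_n$, and they can be solved successively in $\Omega$. Finally, $v^{(Q)}=ev$ holds exactly when $X^{-1}v$ is fixed by $(Q)$.
\end{proof}

Fix a fundamental matrix $X$. Let $B_n\subset\Omega$ be the ring generated over $\F_q[x]$ by the entries of $X_1,\dots,X_n$. Let $F_n$ be its fraction field, and put $F_\infty=\bigcup F_n$. A \emph{level} is a finite extension of $K$ contained in $F_\infty$. We call the datum \emph{infinite} if $[F_\infty:K]=\infty$.

\subsection{Splitting and $p$-rank}

\begin{proposition}\label{prop:basic}
Each $F_n/K$ is Galois, and its group is a $p$-group. Moreover, every level $L$ has the following properties.
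\begin{enumerate}
\item The extension $L/K$ is unramified at all finite places, and $x=0$ splits completely. In particular, the constant field of $L$ is $\F_q$.
\item The place $x=\infty$ is totally ramified in $L$.
\item We have $\gamma(L)=0$ and $N(L)\ge[L:K]+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma\in\Gal(\Omega/K)$. Since $\sigma$ fixes $e$ and $X_0$, Lemma \ref{lem:fundamental} gives
\[
\sigma(X)=X\rho(\sigma),\qquad \rho(\sigma)\in1+T\Mat_d(\F_Q[[T]]).
\]
As $\F_Q\subset\F_q$, the map $\rho$ is a homomorphism and $F_n$ is stable under $\sigma$. The group $G=\Gal(F_n/K)$ is the image of $\rho$ modulo $T^{n+1}$, which is a $p$-group. It suffices to prove (1), (2) and the vanishing of $\gamma$ for $L=F_n$.

By \eqref{eq:AS}, the field $F_n$ is obtained by successively adjoining roots of equations $w^Q-w=xh$ with $h$ integral over $\F_q[x]$. Such an equation stays separable modulo every finite place. Modulo a place above $x=0$ it becomes $w^Q-w=0$, which has $Q$ distinct roots in $\F_q$. Hensel's lemma now gives (1).

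By (1), the group $G$ is also the Galois group of the corresponding connected cover of $\mathbb{P}^1$ over $\overline{\F}_q$. Let $I\subset G$ be an inertia group above $\infty$. If $I\ne G$, then $I$ lies in a normal subgroup of index $p$. This subgroup defines a connected \'etale cover of $\mathbb{P}^1$ of degree $p$, which is impossible. This proves (2).

Theorem \ref{thm:DS} gives $\gamma(F_n)-1=-|G|+(|G|-1)$, so $\gamma(F_n)=0$. The bound on $N(L)$ counts the places above $0$ and $\infty$.
\end{proof}

\subsection{The degree function}

By Proposition \ref{prop:basic}(2), the valuation $-\deg$ of $K$ has a unique extension to a real valuation of each level, and hence of $F_\infty$. We keep the notation $\deg$, with $\deg0=-\infty$. On a level of degree $D$, with place $P$ above $\infty$, we have $\deg=-\ord_P/D$.

The \emph{degree} of a vector or matrix over $F_\infty[[T]]$ is the supremum of the degrees of all coefficients of all entries. If $U$ and $V$ have finite degree, then $\deg(UV)\le\deg U+\deg V$.

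\begin{lemma}\label{lem:deg}
Suppose that $w^q-w=h$ in $F_\infty$. If $\deg h>0$, then $\deg w=(\deg h)/q$. If $\deg h\le qa$ with $a\ge0$, then $\deg w\le a$.
\end{lemma}

\begin{proof}
If $\deg w\le0$, then $\deg h\le0$. If $\deg w>0$, then $\deg h=q\deg w$.
\end{proof}

\section{The genus estimate}\label{sec:genus}

In this section we complete the proof of Theorem \ref{main:genus}. We first bound the Taylor coefficients of $X$. From this we deduce a bound for the operator $d/dx$ on all of $F_\infty$.

\subsection{Taylor expansions}

\begin{definition}\label{def:slope}
Let $\eta$ be a new variable, and write
\[
M=X^{-1}e(x)^{-1}e(x+\eta)X=1+\sum_{i\ge1}M_i\eta^i,\qquad M_i\in\Mat_d(F_\infty[[T]]).
\]
For a real number $c>0$, we say that $X$ has \emph{slope at most $c$} if $\deg M_i\le ci$ for all $i$.
\end{definition}

For the rest of this section, assume that $X$ has slope at most $c$. Since $F_\infty/K$ is separable algebraic, there is a unique homomorphism of $\F_q$-algebras
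\[
\tau:F_\infty\longrightarrow F_\infty[[\eta]]
\]
with $\tau(x)=x+\eta$ and $\tau(h)\equiv h \pmod\eta$. The coefficient of $\eta$ in $\tau(h)$ is $dh/dx$. Consider the subrings
\begin{align*}
\mO&=\Big\{\sum a_i\eta^i:\ \deg a_i\le ci\text{ for all }i\Big\},\\
\mR&=\Big\{\sum a_i\eta^i:\ \sup_i\,(\deg a_i-ci)<\infty\Big\}
\end{align*}
of $F_\infty[[\eta]]$. The ring $\mO$ is closed in the $\eta$-adic topology. The ring $\mR$ contains $\mO$ and $F_\infty[\eta]$.

\begin{lemma}\label{lem:taylor}
We have $\tau(B_n)\subset\mR$ for every $n$.
\end{lemma}

\begin{proof}
We work with matrices over $F_\infty[[\eta]][T]/(T^{n+1})$. The operation $(Q)$ raises coefficients in $F_\infty[[\eta]]$ to the $Q$-th power. Applying $\tau$ to the Lang equation gives $\tau(X)^{(Q)}=e(x+\eta)\tau(X)$. Hence $Z=X^{-1}\tau(X)$ satisfies
\[
Z^{(Q)}=MZ,\qquad Z\equiv1\pmod\eta.
\]
Iterating $Z=M^{-1}Z^{(Q)}$, we get
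\[
Z\equiv M^{-1}\,(M^{-1})^{(Q)}\cdots(M^{-1})^{(Q^{k-1})}\pmod{\eta^{Q^k}}
\]
for every $k\ge1$. By assumption $M$ has coefficients in $\mO$. So does $M^{-1}=\sum_{j\ge0}(1-M)^j$, and therefore so does $Z$. It follows that $\tau(X)=XZ$ has coefficients in $\mR$. Since $\tau(x)\in\mR$ as well, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:derivative}
For every $h\in F_\infty$ we have $\deg(dh/dx)\le\deg h+c$.
\end{proposition}

\begin{proof}
Fix $c'>c$. For a nonzero series $a=\sum a_i\eta^i\in\mR$, put
\[
\delta(a)=\max_i\,(\deg a_i-c'i).
\]
The maximum exists because its terms tend to $-\infty$. The function $-\delta$ is a valuation on $\mR$. Indeed, let $i$ and $j$ be the smallest indices at which $\delta(a)$ and $\delta(b)$ are attained. Then $a_ib_j$ has strictly larger degree than every other term in the coefficient of $\eta^{i+j}$ in $ab$. Hence $\delta(ab)=\delta(a)+\delta(b)$.

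By Lemma \ref{lem:taylor}, the function $-\delta\circ\tau$ is a valuation on $B_n$, and it extends to $F_n$. For $h\in\F_q[x]$, the coefficient of $\eta^i$ in $h(x+\eta)$ has degree at most $\deg h-i$, so $\delta(\tau(h))=\deg h$. The valuation $-\deg$ of $K$ has only one extension to $F_n$. Therefore
\[
\delta(\tau(h))=\deg h\qquad\text{for all nonzero }h\in B_n.
\]
The coefficient of $\eta$ now gives $\deg(dh/dx)\le\deg h+c'$. Letting $c'$ tend to $c$, we find that $h^{-1}dh/dx$ has degree at most $c$ for every nonzero $h\in B_n$. Logarithmic derivatives turn quotients into differences, so the same holds for every $h\in F_n^\times$.
\end{proof}

\subsection{The canonical divisor}

\begin{proof}[Proof of Theorem \ref{main:genus}]
By Proposition \ref{prop:basic}, only the genus remains to be bounded. Let $P$ be the place of $L$ above $\infty$, and let $\pi$ be a uniformizer at $P$. Then $\deg\pi=-1/D$, so Proposition \ref{prop:derivative} gives
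\[
\ord_P(dx)=\ord_P(dx/d\pi)=D\cdot\deg(d\pi/dx)\le cD-1.
\]
The place $P$ is rational. The differential $dx$ has no other zeros or poles, because $L/K$ is unramified at the finite places. Hence $2g(L)-2\le cD-1$.
\end{proof}

\begin{corollary}\label{cor:limit}
Let $(L_n)$ be an increasing sequence of levels of unbounded degree. Then $(L_n)$ is a tower of $p$-rank zero, and its limit is at least $2/c$.
\end{corollary}

\begin{proof}
We have $N(L_n)\to\infty$, so $g(L_n)\to\infty$ by Weil's bound. Now apply Theorem \ref{main:genus}.
\end{proof}

\section{The optimal tower}\label{sec:cyclic}

In this section we prove Theorem \ref{main:optimal}. Write $q=p^f$, $r=p^j$ and $s=p^{f-j}$, where $0<j<f$.

\subsection{The Lang datum}

Take $Q=p$ and $d=f$, and index rows and columns by $\Z/f$. Put
\[
e_0=\sum_{i\in\Z/f}E_{i,i+1},\qquad e=e_0\,(1+xTE_{0j}).
\]
This is a Lang datum. A column vector $v$ satisfies $v^{(p)}=ev$ exactly when its entries are $y,y^{(p)},\dots,y^{(p^{f-1})}$ for a series $y$ with
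\begin{equation}\label{eq:scalar}
y^{(q)}-y=xT\,y^{(r)}.
\end{equation}

\begin{lemma}\label{lem:scalar}
If $y\in F_\infty[[T]]$ satisfies $y^{(q)}-y=\pm xTy^{(r)}$, then $\deg y^{(r)}\le1/(s-1)$. The same holds with $r$ and $s$ exchanged.
\end{lemma}

\begin{proof}
Put $a=1/(q-r)$, so that $1+ra=qa$. The coefficients of $y$ satisfy $y_0\in\F_q$ and $y_n^q-y_n=\pm xy_{n-1}^r$. By induction and Lemma \ref{lem:deg}, we get $\deg y_n\le a$ for all $n$. Finally, $ra=1/(s-1)$.
\end{proof}

\subsection{The slope}

\begin{proposition}\label{prop:cyclic}
A fundamental matrix $X$ of this datum has slope at most
\[
\frac1{r-1}+\frac1{s-1}.
\]
\end{proposition}

\begin{proof}
Put $V=X^{-1}$ and $v_i=\col_i(V)$. Since $E_{0j}^2=0$, we have $e(x)^{-1}e(x+\eta)=1+\eta TE_{0j}$. Hence
\[
M=1+\eta T\,v_0\cdot\row_j(X).
\]
Each entry of $\row_j(X)$ is $y^{(r)}$ for a solution $y$ of \eqref{eq:scalar}. So $\deg\row_j(X)\le1/(s-1)$ by Lemma \ref{lem:scalar}.

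Inverting the Lang equation gives $V^{(p)}e_0=V(1-xTE_{0j})$. In terms of columns, this says
\[
v_{i-1}^{(p)}=v_i\quad(i\ne j),\qquad v_{j-1}^{(p)}=v_j-xTv_0.
\]
Put $z=v_j$. The first relations give $v_{j+k}=z^{(p^k)}$ for $0\le k<f$. In particular $v_0=z^{(s)}$, and the last relation becomes
\[
z^{(q)}-z=-xT\,z^{(s)}.
\]
Lemma \ref{lem:scalar} gives $\deg v_0\le1/(r-1)$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:optimal}]
The series $y=\sum y_nT^n$ solves \eqref{eq:scalar}. By Lemma \ref{lem:fundamental} we have $y_n\in F_n$, so each $L_n$ is a level. Lemma \ref{lem:deg} gives $\deg y_n=(1+r\deg y_{n-1})/q$, and hence
\[
\deg y_n=\frac{1+s+\dots+s^{n-1}}{q\,s^{n-1}}\qquad(n\ge1).
\]
The numerator is prime to $p$, so $[L_n:K]\ge qs^{n-1}$. The theorem now follows from Proposition \ref{prop:cyclic} and Corollary \ref{cor:limit}. When $r=s$, the number \eqref{eq:BBGS} equals the upper bound $\sqrt q-1$.
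\end{proof}

\begin{example}
Let $r=s=\ell$. Then $L_1=\F_q(y_1)$ is rational. The element $w=y_2^\ell+y_2-y_1^{\ell+1}$ satisfies
\[
w^\ell-w=y_2^q-y_2-(y_1^q-y_1)y_1^\ell=0.
\]
So $w\in\F_\ell$, and $L_2$ is the Hermitian function field.
\end{example}

\section{Fields of non-square order}\label{sec:two}

In this section we prove Theorems \ref{main:odd} and \ref{main:prime}. We take $e$ to be a product of two one-parameter subgroups. The slope is then bounded by the larger of two contributions, one from each factor. When $q=rs$ is not a square, $r$ and $s$ must be unequal. We compensate for this by using subgroups of different degrees.

\subsection{Two one-parameter subgroups}

Let $q=rs$, where $r,s\ge1$ are powers of $p$. The value $s=1$ is now allowed. Let $d\in\{2,3\}$ with $d\le p$, and index rows and columns by $1,\dots,d$. Put
\[
J=\sum_{i=1}^{d-1}E_{i,i+1},\qquad u(z)=\sum_{k=0}^{d-1}\frac{(zTJ)^k}{k!},\qquad l(z)=1+zTE_{d1}.
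\]
Since $J^d=0$ and $E_{d1}^2=0$, we have $u(z+z')=u(z)u(z')$ and $l(z+z')=l(z)l(z')$. We use the Lang datum
\begin{equation}\label{eq:datum}
Q=q,\qquad e=u(x^s)\,l(x).
\end{equation}

\begin{lemma}\label{lem:infinite}
The datum \eqref{eq:datum} is infinite.
\end{lemma}

\begin{proof}
Suppose that $F_\infty/K$ is finite. Choose a place of $F_\infty$ above $x=1$, with residue field $\F_{q^k}$. The coefficients of $X$ are integral over $\F_q[x]$. So $X$ reduces to a matrix $\overline X\in\GL_d(\F_{q^k}[[T]])$ with $\overline X^{(q)}=e(1)\overline X$. As $e(1)$ has entries in $\F_p[T]$, iterating $k$ times gives $e(1)^k=1$. The trace of $e(1)$ is then algebraic over $\F_p$. But this trace is $d+T^d/(d-1)!$, a contradiction.
\end{proof}

\subsection{Rows and columns}

Define positive numbers
\[
b=\frac{q+(d-1)s}{q-1},\qquad a_i=\frac{(d-i)s+b}{q}\quad(1\le i\le d).
\]
They satisfy
\[
a_d<\dots<a_1=\frac{(d-1)s+1}{q-1}=b-1.
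\]

\begin{lemma}\label{lem:rows}
Let $\varepsilon=\pm1$, and let $U,V\in\Mat_d(F_\infty[[T]])$ satisfy
\[
V=l(\varepsilon x)\,U,\qquad U^{(q)}=u(\varepsilon x^s)\,V.
\]
Then $\deg\row_i(U)\le a_i$ for all $i$. Moreover, $\deg\row_i(V)\le a_i$ for $i<d$, and $\deg\row_d(V)\le b$.
\end{lemma}

\begin{proof}
Write $U_{i,n}$ and $V_{i,n}$ for the coefficients of $T^n$ in the $i$-th rows, taken to be zero when $n<0$. The first equation says
\begin{equation}\label{eq:V}
V_{i,n}=U_{i,n}\quad(i<d),\qquad V_{d,n}=U_{d,n}+\varepsilon xU_{1,n-1}.
\end{equation}
The second then says
\begin{align*}
U_{i,n}^{(q)}-U_{i,n}&=\sum_{k=1}^{d-i}\frac{(\varepsilon x^s)^k}{k!}\,V_{i+k,n-k}\qquad(i<d),\\
U_{d,n}^{(q)}-U_{d,n}&=\varepsilon xU_{1,n-1}.
\end{align*}
Assume the bounds for all coefficients of index less than $n$. In particular, all such coefficients of $V$ have degree at most $b$. For $i<d$, the right hand side has degree at most $(d-i)s+b=qa_i$. For $i=d$, it has degree at most $1+a_1=qa_d$. Lemma \ref{lem:deg} gives $\deg U_{i,n}\le a_i$ for all $i$. The bounds for $V_{i,n}$ follow from \eqref{eq:V}.
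\end{proof}

\begin{proposition}\label{prop:two}
A fundamental matrix $X$ of the datum \eqref{eq:datum} has slope at most $c_d$, where
\[
c_2=\frac{\max\{2s+2,\ 2r+2\}}{q-1},\qquad
c_3=\frac{\max\{4s+2,\ r+3+(r+1)/q\}}{q-1}.
\]
\end{proposition}

\begin{proof}
Put $Y=l(x)X$, so that $X^{(q)}=u(x^s)Y$. Lemma \ref{lem:rows} with $\varepsilon=1$ bounds the rows of $X$ and $Y$.

Let $\dagger$ denote reflection in the antidiagonal, so $(U^\dagger)_{ij}=U_{d+1-j,\,d+1-i}$. It reverses products and fixes both $J$ and $E_{d1}$. Inverting the equations for $X$ and $Y$ and applying $\dagger$, we see that $(X^{-1})^\dagger$ and $(Y^{-1})^\dagger$ satisfy the hypotheses of Lemma \ref{lem:rows} with $\varepsilon=-1$. Therefore
\[
\deg\col_d(X^{-1})\le a_1,\qquad \deg\col_1(Y^{-1})\le b,
\]
and $\deg\col_2(Y^{-1})\le a_2$ when $d=3$.

Since $(x+\eta)^s=x^s+\eta^s$, we have
\[
e(x)^{-1}e(x+\eta)=l(-x)\,u(\eta^s)\,l(x)\,l(\eta).
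\]
It follows that
\[
M=\Big(\sum_{k=0}^{d-1}\frac{(\eta^sT\,Y^{-1}JY)^k}{k!}\Big)\big(1+\eta T\,X^{-1}E_{d1}X\big).
\]
So it suffices to prove
\begin{equation}\label{eq:two}
\deg(X^{-1}E_{d1}X)\le c_d,\qquad \deg(Y^{-1}JY)\le sc_d.
\end{equation}

The first matrix is $\col_d(X^{-1})\row_1(X)$. Its degree is at most
\[
2a_1=\frac{2(d-1)s+2}{q-1}\le c_d.
\]
For $d=2$, the second matrix is $\col_1(Y^{-1})\row_2(Y)$. Its degree is at most
\[
2b=s\cdot\frac{2r+2}{q-1}\le sc_2.
\]
For $d=3$, the second matrix is $\col_1(Y^{-1})\row_2(Y)+\col_2(Y^{-1})\row_3(Y)$. Its degree is at most
\[
b+a_2=\frac{s(r+2)}{q-1}+\frac{s(q+r+1)}{q(q-1)}
=s\cdot\frac{r+3+(r+1)/q}{q-1}\le sc_3.
\]
This proves \eqref{eq:two}.
\end{proof}

Lemma \ref{lem:infinite}, Proposition \ref{prop:two} and Corollary \ref{cor:limit} together give the following.

\begin{corollary}\label{cor:two}
The fields $F_n$ attached to \eqref{eq:datum} form a tower of $p$-rank zero with limit at least $2/c_d$. In particular, $A(q)\ge2/c_d$.
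\end{corollary}

\subsection{Lower bounds for Ihara's constant}

\begin{proof}[Proof of Theorem \ref{main:odd}]
Take $d=3$, $r=p^{m+1}$ and $s=p^m$. Then $(r+1)/q=p^{-m}+q^{-1}<1$. If $p\ge5$, then $r+3>4s+2$, so the second term in the definition of $c_3$ is the larger. If $p=3$, then $r+4=3s+4\le4s+2$, so the first term is the larger. Corollary \ref{cor:two} gives the stated bounds.

For the comparison with \eqref{eq:BBGS}, note that
\[
(q-1)\Big(\frac1{r-1}+\frac1{s-1}\Big)=r+s+\frac{r-1}{s-1}+\frac{s-1}{r-1}>r+s+p.
\]
Since $p\ge3$, the right hand side is at least $4s+3$ and at least $r+6$. Hence it exceeds $(q-1)c_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:prime}]
Take $q=r=p$ and $s=1$. For $p=2$ we use $d=2$, and $c_2=6$. For odd $p$ we use $d=3$, and
\[
c_3=\frac{p+4+1/p}{p-1}.
\]
Now apply Corollary \ref{cor:two}.
\end{proof}

\begin{example}
For $q=r=d=2$ and $s=1$, a column vector with entries $y,z$ solves the Lang equation exactly when
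\[
z^{(2)}=z+xTy,\qquad y^{(2)}=y+xTz^{(2)}.
\]
If the $w_n$ satisfy \eqref{eq:binary}, then $y=\sum w_{2k}T^{2k}$ and $z=\sum w_{2k+1}T^{2k+1}$ form such a solution. So the fields $\F_2(x,w_1,\dots,w_n)$ are levels. Lemma \ref{lem:deg} gives $\deg w_{2k+1}=3/2-2^{-k}$, so their degrees are unbounded. By Corollary \ref{cor:limit}, they form a tower of $2$-rank zero with limit at least $1/3$.
\end{example}

\subsection{Torsion limits and codes}

\begin{proof}[Proof of Corollary \ref{main:cor}]
Part (1) is Corollary \ref{cor:two} with $d=2$, $r=q$ and $s=1$. Part (2) follows from Theorem \ref{main:optimal}, since a Jacobian of $p$-rank zero has no nonzero point of $p$-power order.

For (3), let $H_q$ be the $q$-ary entropy function. At relative distance $\theta$, the Gilbert--Varshamov bound gives the asymptotic rate $1-H_q(\theta)$. Algebraic geometry codes give at least $1-\theta-1/A(q)$, by \cite{TVZ}. At $\theta=(q-1)/(2q-1)$ one has
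\[
H_q(\theta)-\theta=\log_q(2-1/q).
\]
By continuity, it suffices to show that $1/A(125)<\log_{125}(249/125)$. Theorem \ref{main:odd} gives $A(125)\ge15500/1763>8$, and $(249/125)^8>125$.
\end{proof}

\begin{thebibliography}{BBGS15}

\bibitem[AS02]{AS} A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002).

\bibitem[Abr95]{Abrashkin} V.~Abrashkin, \emph{Ramification filtration of the Galois group of a local field}, Amer. Math. Soc. Transl. Ser.~2 \textbf{166} (1995).

\bibitem[AST]{AST} N.~Anbar, H.~Stichtenoth and S.~Tutdere, \emph{Asymptotically good towers of function fields with small $p$-rank}, Finite Fields Appl.

\bibitem[And86]{Anderson} G.~Anderson, \emph{$t$-motives}, Duke Math. J. \textbf{53} (1986).

\bibitem[AM02]{AM} B.~Angl\`es and C.~Maire, \emph{A note on tamely ramified towers of global function fields}, Finite Fields Appl. \textbf{8} (2002).

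\bibitem[BB10]{BB} A.~Bassa and P.~Beelen, \emph{The Hasse--Witt invariant in some towers of function fields over finite fields}, Bull. Braz. Math. Soc. \textbf{41} (2010).

\bibitem[BBGS15]{BBGS} A.~Bassa, P.~Beelen, A.~Garcia and H.~Stichtenoth, \emph{Towers of function fields over non-prime finite fields}, Mosc. Math. J. \textbf{15} (2015).

\bibitem[CCX14]{CCX} I.~Cascudo, R.~Cramer and C.~Xing, \emph{Torsion limits and Riemann--Roch systems for function fields and applications}, IEEE Trans. Inform. Theory \textbf{60} (2014).

\bibitem[Cre84]{Crew} R.~Crew, \emph{Etale $p$-covers in characteristic $p$}, Compositio Math. \textbf{52} (1984).

\bibitem[DV83]{DV} V.~Drinfeld and S.~Vl\u{a}du\c{t}, \emph{Number of points of an algebraic curve}, Funct. Anal. Appl. \textbf{17} (1983).

\bibitem[DM13]{DM} I.~Duursma and K.-H.~Mak, \emph{On lower bounds for the Ihara constants $A(2)$ and $A(3)$}, Compos. Math. \textbf{149} (2013).

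\bibitem[Elk01]{Elkies} N.~Elkies, \emph{Explicit towers of Drinfeld modular curves}, European Congress of Mathematics, Vol.~II, Progr. Math. \textbf{202}, Birkh\"auser, 2001.

\bibitem[Fon85]{Fontaine} J.-M.~Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. \textbf{81} (1985).

\bibitem[GS95]{GS} A.~Garcia and H.~Stichtenoth, \emph{A tower of Artin--Schreier extensions of function fields attaining the Drinfeld--Vladut bound}, Invent. Math. \textbf{121} (1995).

\bibitem[HS13]{HS} L.~Hall-Seelig, \emph{New lower bounds for the Ihara function for small primes}, J. Number Theory \textbf{133} (2013).

\bibitem[Har80]{Harbater} D.~Harbater, \emph{Moduli of $p$-covers of curves}, Comm. Algebra \textbf{8} (1980).

\bibitem[Iha81]{Ihara} Y.~Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo \textbf{28} (1981).

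\bibitem[Kat86]{Katz} N.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier \textbf{36} (1986).

\bibitem[Lan56]{Lang} S.~Lang, \emph{Algebraic groups over finite fields}, Amer. J. Math. \textbf{78} (1956).

\bibitem[LM02]{LM} W.-C.~W.~Li and H.~Maharaj, \emph{Coverings of curves with asymptotically many rational points}, J. Number Theory \textbf{96} (2002).

\bibitem[Mor24]{Mornev} M.~Mornev, \emph{Local monodromy of Drinfeld modules}, Compos. Math. \textbf{160} (2024).

\bibitem[Ser83]{Serre} J.-P.~Serre, \emph{Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris \textbf{296} (1983).

\bibitem[Sti09]{Stichtenoth} H.~Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Grad. Texts in Math. \textbf{254}, Springer, 2009.

\bibitem[Tem01]{Temkine} A.~Temkine, \emph{Hilbert class field towers of function fields over finite fields and lower bounds for $A(q)$}, J. Number Theory \textbf{87} (2001).

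\bibitem[TVZ82]{TVZ} M.~Tsfasman, S.~Vl\u{a}du\c{t} and T.~Zink, \emph{Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound}, Math. Nachr. \textbf{109} (1982).

\bibitem[Zin85]{Zink} T.~Zink, \emph{Degeneration of Shimura surfaces and a problem in coding theory}, Fundamentals of Computation Theory, Lecture Notes in Comput. Sci. \textbf{199}, Springer, 1985.

\end{thebibliography}

\end{document}
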